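\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}

\title{Some vanishing Veronese syzygies}
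\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in characteristic zero the $d$-th Veronese embedding of a projective space of any dimension satisfies property $N_{2d}$, and property $N_{2d+1}$ if $d\ge4$. The best general bound previously known to us is $N_{d+1}$. In particular, we prove the Ottaviani--Paoletti conjecture for $d=4$. We also determine, for every $d$, exactly how long the resolution of the Veronese module $\bigoplus_{q}\Sym^{qd-1}V$ stays linear. The proofs lift a recursion for plethysm coefficients to the level of complexes.
\end{abstract}

\maketitle

\section{Introduction}

The Veronese embeddings of projective space are among the simplest projective varieties, yet their minimal free resolutions are unknown in general. It is not even known for how many steps these resolutions are linear. In 1984, Green showed that the $d$-th Veronese embedding has linear syzygies for at least $d$ steps \cite{Gre}, and Bruns, Conca and R\"omer later improved this to $d+1$ steps in characteristic zero \cite{BCR}. The whole resolution is known when $d=2$ \cite{JPW}. There is also a good asymptotic picture when the dimension is fixed and $d$ grows \cite{EL,EEL,Park}, but the vanishing ranges it provides involve constants depending on the dimension.

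Our main result doubles the range in Green's theorem, uniformly in the dimension. To state it we need some notation. Throughout, $d\ge2$ is an integer and $V$ is a finite-dimensional complex vector space. We write $S^r:=\Sym^rV$, which is zero for $r<0$.

\begin{definition}\label{def:K}
For integers $p$ and $r$, let $K_p(r)=K_p(r;V)$ be the homology at the middle term of the Koszul complex
\[ \Lambda^{p+1}S^d\otimes S^{r-d}\longrightarrow\Lambda^pS^d\otimes S^r\longrightarrow\Lambda^{p-1}S^d\otimes S^{r+d}. \]
The $d$-th Veronese embedding of $\PP(V)$ satisfies property $N_p$ if $K_i(qd)=0$ for all $i\le p$ and all $q\ge2$.
\end{definition}

Thus $K_p(qd+b)$ is the Koszul cohomology group usually written $K_{p,q}(\PP(V),\cO(b);\cO(d))$. It is the part of degree $p+q$ of the $p$-th Tor of the Veronese module $\bigoplus_iS^{id+b}$ over $\Sym(S^d)$. In this notation, Green's theorem says that $K_p(r)=0$ for $p\le r-d$, and the improvement in \cite{BCR} extends this to $p\le r-d+1$ when $r\ge2d-1$. Ottaviani and Paoletti showed that $N_{3d-2}$ fails on $\PP^n$ for all $n\ge2$ and $d\ge3$, and predicted that this is the first failure \cite{OP}.

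\begin{conjecture}[Ottaviani--Paoletti]\label{conj:OP}
For all $n\ge2$ and $d\ge3$, the $d$-th Veronese embedding of $\PP^n$ satisfies $N_{3d-3}$.
\end{conjecture}

This is known for $n=2$ (see \cite{Bir,OP}), and Vu proved it for $d=3$ \cite{Vu}. For $d\le r\le2d-2$, Green's bound is already attained on $\PP^1$. We show that it can be doubled for every larger $r$.

\begin{theorem}\label{thm:main}
If $r\ge2d-1$ and $p\le2(r-d)$, then $K_p(r;V)=0$ for every $V$. Moreover, $K_{2d-1}(2d-1;V)\ne0$ whenever $\dim V\ge3$.
\end{theorem}

In particular, if $\dim V\ge3$ then the resolution of $\bigoplus_{q\ge1}S^{qd-1}$ is linear for exactly $2d-2$ steps. So for this module the non-vanishing range of Ein, Erman and Lazarsfeld \cite{EEL} begins at the right place, for all $d$ and in all dimensions. For the Veronese ring itself we obtain the following.

\begin{theorem}\label{thm:Np}
The $d$-th Veronese embedding of every projective space satisfies $N_{2d}$, and it satisfies $N_{2d+1}$ if $d\ge4$. Hence Conjecture~\ref{conj:OP} holds for $d=3$ and $d=4$. For $d\ge5$, it holds for all $n$ provided that it holds for $n=d-2$.
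\end{theorem}

The case $d=4$ is new to our knowledge. We do not prove Conjecture~\ref{conj:OP} for $d\ge5$. As in \cite{BCR}, bounds for the polynomial ring pass to its quotients.

\begin{corollary}\label{cor:rings}
Let $A$ be a quotient of $S=\Sym V$ by a homogeneous ideal, and suppose that $\Tor^S_i(A,\C)$ is concentrated in degrees at most $id$ for all $i\ge1$. Then the Veronese subring $A^{(d)}=\bigoplus_qA_{qd}$ satisfies $N_{2d}$, and it satisfies $N_{2d+1}$ if $d\ge4$.
\end{corollary}

The hypothesis holds for any given $A$ once $d$ is large, and it holds for all $d\ge2$ if $A$ is Koszul (see \cite{ACI}).

The method comes from the study of plethysm. Law and Okitani proved a recursion which deletes the first column of a constituent of $s_\lambda\circ s_{(m)}$, at the cost of an alternating sum of skew terms in which the inner degree drops from $m$ to $m-1$ \cite[Theorem A]{LO1}. In \cite{LO2} they used it to prove stability theorems, by working with skew shapes throughout; a related use of vertex operators goes back to Carr\'e and Thibon \cite{CT}. The complex in Definition~\ref{def:K} is built from plethysms, but an identity between multiplicities only sees its Euler characteristic. We therefore replace the alternating sum by a complex. The drop in inner degree is what produces the vanishing: on a line, the skew terms contain exterior powers of $\Sym^{d-1}\C^2$, and these are zero beyond the $d$-th. Our other main tool, Bott's theorem, was applied to such syzygies earlier in \cite{Man,OP}.

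Section~\ref{sec:prelims} collects the results that we quote, Section~\ref{sec:proof} contains the proofs, and Section~\ref{sec:qs} discusses what remains open.

\section{Preliminaries}\label{sec:prelims}

Our references for partitions and Schur functors are \cite{Mac,Wey}. For a partition $\alpha$ with $l(\alpha)$ parts, let $\bar\alpha:=(\alpha_2,\alpha_3,\dotsc)$ and $\hat\alpha:=\alpha-(1^{l(\alpha)})$ be the results of deleting its first row and its first column respectively. Schur functors are indexed so that $\Sc_{(m)}=\Sym^m$. If $\Phi$ is a polynomial functor, we write $\Phi(E\oplus\C)_{[m]}$ for the part of $\Phi(E\oplus\C)$ of degree $m$ in the summand $\C$. Then $\Sc_\alpha(E\oplus\C)_{[m]}=\Sc_{\alpha/(m)}E$, so by Pieri's rule
\begin{equation}\label{eq:pieri}
\Sc_\alpha(E\oplus\C)_{[m]}=0\ \text{ if }m>\alpha_1,\qquad\text{and}\qquad\Sc_\alpha(E\oplus\C)_{[\alpha_1]}=\Sc_{\bar\alpha}E.
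\end{equation}

The assignment $V\mapsto K_p(r;V)$ is a polynomial functor, hence a direct sum of Schur functors. We have $K_p(r;V)\ne0$ if and only if some $\Sc_\lambda$ with $l(\lambda)\le\dim V$ occurs in it. In proving vanishing we may therefore assume that $\dim V\ge3$.

Let $X=\PP(V)$ be the space of one-dimensional quotients of $V$, and let $G$ be the Grassmannian of two-dimensional quotients. They carry tautological sequences
\[ 0\to R_1\to V\otimes\cO_X\to\cO_X(1)\to0\qquad\text{and}\qquad0\to R_2\to V\otimes\cO_G\to Q\to0. \]
Let $M$ be the kernel of $S^d\otimes\cO_X\to\cO_X(d)$. For $b\ge0$, the exact sequence
\[ 0\to\Lambda^{p+1}M(b)\to\Lambda^{p+1}S^d\otimes\cO_X(b)\to\Lambda^pM(b+d)\to0 \]
gives the standard identification
\begin{equation}\label{eq:H1}
K_p(d+b)\cong H^1\big(X,\Lambda^{p+1}M(b)\big).
\end{equation}

\begin{theorem}[Bott; see {\cite[\S4.1]{Wey}}]\label{thm:bott}
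\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $0\to R\to V\otimes\cO\to Q'\to0$ be the tautological sequence on the Grassmannian of $q$-dimensional quotients of $V$. Let $\mu$ and $\gamma$ be partitions with at most $q$ and $\dim V-q$ parts respectively. If the sequence
\[ (\mu_1+q,\ \dotsc,\ \mu_q+1,\ \gamma_1,\ \gamma_2-1,\ \gamma_3-2,\ \dotsc) \]
of length $\dim V$ has a repeated entry, then $\Sc_\mu Q'\otimes\Sc_\gamma R$ has no cohomology. Otherwise it has cohomology in just one degree, namely the number of pairs of entries that are in increasing order.
\item Let $E$ be a vector bundle, and let $\rho$ be the projection from its bundle of one-dimensional quotients, with tautological sequence $0\to R\to\rho^*E\to T\to0$. The natural surjection $\rho^*\Sc_\alpha E\to T^{\alpha_1}\otimes\Sc_{\bar\alpha}R$ induces an isomorphism $\Sc_\alpha E\cong\mathbf{R}\rho_*(T^{\alpha_1}\otimes\Sc_{\bar\alpha}R)$.
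\end{enumerate}
\end{theorem}

Next we describe the complex that deletes a first row. Choose a basis of a vector space $E$. For each basis vector $z$, let $D_z$ be the endomorphism of $E\oplus\C$ that sends $z$ to $1\in\C$ and kills $\C$ and the other basis vectors. The operator $\delta:=\sum_z(z\wedge-)\otimes D_z$ does not depend on the basis. For each $s\ge1$ it makes the spaces
\begin{equation}\label{eq:kostant}
\Lambda^cE\otimes\Sc_\alpha(E\oplus\C)_{[s+c]}=\Lambda^cE\otimes\Sc_{\alpha/(s+c)}E\qquad(c\ge0)
\end{equation}
into a complex. This is a weight space of the cochain complex of the abelian Lie algebra $\operatorname{Hom}(E,\C)$ with coefficients in $\Sc_\alpha(E\oplus\C)$, so its cohomology is given by Kostant's theorem.

\begin{theorem}[Kostant \cite{Kos}]\label{thm:kostant}
The complex \eqref{eq:kostant} is exact unless $\alpha_{c+1}=s+c$ for some $c\ge0$. In that case $c$ is unique, and the cohomology is concentrated in degree $c$, where it is isomorphic as a $\GL(E)$-module to $\Sc_\gamma E$ with
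\begin{equation}\label{eq:gamma}
\gamma=(\alpha_1+1,\dotsc,\alpha_c+1,\alpha_{c+2},\alpha_{c+3},\dotsc).
\end{equation}
\end{theorem}

By equivariance, the same holds when $E$ is a vector bundle.

Finally, if $\mathsf{A}$ is a bounded complex of vector bundles, then $\Lambda^k\mathsf{A}$ denotes the sign-isotypic summand of $\mathsf{A}^{\otimes k}$, formed with the Koszul sign rule. We have $\Lambda^k(\mathsf{A}\oplus\mathsf{B})=\bigoplus_m\Lambda^m\mathsf{A}\otimes\Lambda^{k-m}\mathsf{B}$. If $\mathsf{A}$ is a left resolution of a vector bundle $F$, then $\Lambda^k\mathsf{A}$ is a left resolution of $\Lambda^kF$ by the K\"unneth formula. Homological degree $a$ means cohomological degree $-a$, and $\HH$ denotes hypercohomology.

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:Np}}\label{sec:proof}

The argument has three steps.
\begin{itemize}
\item[(a)] We resolve $\Lambda^kM$ by Schur functors $\Sc_\alpha R_1$ and filter by the length of the first row of $\alpha$. Short first rows contribute nothing to $H^1$, and long ones can be deleted by passing from $X$ to $G$ (Lemma~\ref{lem:a}).
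\item[(b)] We express the result of this deletion through skew terms of inner degree $d-1$. These vanish (Lemma~\ref{lem:b}), and the remaining error terms lie in the wrong cohomological degree (Proposition~\ref{prop:b}).
\item[(c)] We delete the first column of a constituent of $K_p(r)$ in order to bound its number of rows (Lemma~\ref{lem:c}).
\end{itemize}
Steps (a) and (b) give Theorem~\ref{thm:main}, and Step (c) is then used for Theorem~\ref{thm:Np}.

We first set up the resolution. Fix $k\ge1$, and let $E$ be a vector space or vector bundle equipped with a linear map $\varphi$ to $V$. Define complexes $\sM(E)$ and $\sW(E)$, in homological degrees $0\le a\le d-1$, by
\[ \sM(E)_a:=\Lambda^{a+1}E\otimes S^{d-1-a}\qquad\text{and}\qquad\sW(E)_a:=\Lambda^aE\otimes S^{d-1-a}, \]
with the Koszul differentials given by $\varphi$. Suppose that $\varphi$ is the inclusion of a subbundle with quotient $Q'$. Then $\sW(E)$ resolves $\Sym^{d-1}Q'$, and $\sM(E)$ resolves the kernel of $S^d\otimes\cO\to\Sym^dQ'$. Put $\sF(E):=\Lambda^k\sM(E)$, so that $\sF(R_1)$ resolves $\Lambda^kM$.

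The term $\sF(E)_a$ is a polynomial functor of $E$, homogeneous of degree $k+a$. Hence
\[ \sF(E)_a=\bigoplus_{\alpha\vdash k+a}\Sc_\alpha E\otimes U_\alpha \]
for some vector spaces $U_\alpha$ that do not depend on $E$ or $\varphi$. The differential $\partial$ is obtained from a natural transformation $\sF(E)_a\to\sF(E)_{a-1}\otimes E\otimes V^*$ by pairing with $\varphi$. By Pieri's rule, it maps the summand indexed by $\alpha$ into summands indexed by partitions obtained from $\alpha$ by removing a box. The summands with $\alpha_1\le s$ therefore form a subcomplex $\sF^{\le s}(E)$, and we set $\sF^s(E):=\sF^{\le s}(E)/\sF^{\le s-1}(E)$.

We always equip $E\oplus\C$ with the map to $V$ that is $\varphi$ on $E$ and zero on $\C$. Then $\partial$ preserves the degree in $\C$, so we may define the complex
\[ \sG^s(E):=\sF^{\le s}(E\oplus\C)_{[s]}. \]
By \eqref{eq:pieri}, it is the sum of the terms $\Sc_{\bar\alpha}E\otimes U_\alpha$ over the partitions $\alpha$ with $\alpha_1=s$. In other words, $\sG^s$ is $\sF^s$ with the first row deleted.

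\begin{lemma}\label{lem:a}
Let $b\ge0$. If $s\le b+1$, then $\HH^1\big(X,\sF^s(R_1)(b)\big)=0$. If $s\ge b+2$, then
\[ \HH^1\big(X,\sF^s(R_1)(b)\big)\cong\HH^0\big(G,\Theta\otimes\sG^s(R_2)\big),\qquad\text{where }\Theta:=\Sc_{(s-1,\,b+1)}Q. \]
\end{lemma}

\begin{proof}
If $\alpha_1\le b+1$, then the sequence $(b+1,\alpha_1,\alpha_2-1,\dotsc)$ is weakly decreasing, so $\Sc_\alpha R_1(b)$ has no higher cohomology by Theorem~\ref{thm:bott}(i). Since $\sF^s(R_1)$ lies in non-positive cohomological degrees, the first claim follows.

Now let $s\ge b+2$. Let $Y$ be the variety of flags of quotients of $V$ of dimensions two and one, with projections $\rho\colon Y\to X$ and $\pi\colon Y\to G$. We omit pullbacks from the notation. On $Y$ we have $R_2\subset R_1$, and the quotient $T:=R_1/R_2$ is isomorphic to $\det Q\otimes\cO(-1)$. The map $\rho$ exhibits $Y$ as the bundle of one-dimensional quotients of $R_1$, and $\pi$ exhibits it as that of $Q$.

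Split $R_1=R_2\oplus T$ locally. The differential of $\sF^{\le s}(R_1)$ is the sum of a part coming from $\varphi|_{R_2}$, which preserves the degree in $T$, and a part coming from $\varphi|_T$, which lowers it. So the terms of degree less than $s$ in $T$ form a subcomplex, and this subcomplex does not depend on the splitting. By \eqref{eq:pieri}, it contains $\sF^{\le s-1}(R_1)$ and its quotient is $T^s\otimes\sG^s(R_2)$. We obtain a map of complexes
\[ \rho^*\sF^s(R_1)\longrightarrow T^s\otimes\sG^s(R_2), \]
which on each summand is the surjection in Theorem~\ref{thm:bott}(ii). Hence
\[ \HH^1\big(X,\sF^s(R_1)(b)\big)\cong\HH^1\big(Y,(\det Q)^s\otimes\cO(b-s)\otimes\sG^s(R_2)\big). \]
As $b-s\le-2$, we have $\pi_*\cO(b-s)=0$ and $R^1\pi_*\cO(b-s)=(\Sym^{s-b-2}Q)^*\otimes(\det Q)^{-1}$. Tensoring the latter with $(\det Q)^s$ gives $\Theta$, and the second claim follows from the projection formula.
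\end{proof}

The next lemma is our substitute for the recursion of \cite{LO1}. It concerns rows rather than columns because $\sM(E)$ is built from exterior powers of $E$.

\begin{lemma}\label{lem:b}
Let $s\ge d+1$. Then $\sG^s(R_2)$ is a subcomplex of a bounded exact complex $\sC$ of vector bundles on $G$ with the following property. The quotient $\sC/\sG^s(R_2)$ has a finite filtration whose graded pieces are quasi-isomorphic to direct sums of bundles $\Sc_\gamma R_2$ placed in cohomological degree $c+k-|\alpha|$, where
\[ c\ge1,\qquad\alpha_{c+1}=s+c, \]
and $\gamma$ is given by \eqref{eq:gamma}.
\end{lemma}

\begin{proof}
For $c\ge0$, consider the complex
\[ \sC^c:=\Lambda^cR_2\otimes\sF(R_2\oplus\C)_{[s+c]}. \]
The operator $\delta$ of \eqref{eq:kostant} maps $\sC^c$ to $\sC^{c+1}$. Locally, each automorphism $1+tD_z$ of $R_2\oplus\C$ commutes with the map to $V$, because that map is zero on $\C$. It therefore induces an automorphism of the complex $\sF(R_2\oplus\C)$. Differentiating in $t$ shows that $D_z$, and hence $\delta$, commutes with $\partial$. So the $\sC^c$ form a double complex, and we let $\sC$ be its total complex.

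Since $\Lambda^{a+1}(E\oplus\C)=\Lambda^{a+1}E\oplus\Lambda^aE$, we have $\sM(E\oplus\C)\cong\sM(E)\oplus\sW(E)$ as complexes, the two summands having degrees $0$ and $1$ in $\C$. Thus
\[ \sC^c\cong\Lambda^cR_2\otimes\Lambda^{s+c}\sW(R_2)\otimes\Lambda^{k-s-c}\sM(R_2). \]
Here $\Lambda^{s+c}\sW(R_2)$ resolves $\Lambda^{s+c}(\Sym^{d-1}Q)$. This bundle is zero, because $\Sym^{d-1}Q$ has rank $d$ and $s+c>d$. Hence every $\sC^c$ is exact, and so is $\sC$.

Now filter $\sC$ by the homological degree $a$ in $\sF$. Each graded piece is the direct sum, over $\alpha\vdash k+a$, of the complexes \eqref{eq:kostant} tensored with $U_\alpha$ and shifted so that their $c$-th terms lie in cohomological degree $c-a=c+k-|\alpha|$. By Theorem~\ref{thm:kostant} and \eqref{eq:pieri}, the kernel of $\delta$ on $\sC^0$ is exactly $\sG^s(R_2)$. So $\sG^s(R_2)$ is a subcomplex of $\sC$, and passing to the quotient removes precisely the cohomology with $c=0$. The cohomology with $c\ge1$ is described by Theorem~\ref{thm:kostant}.
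\end{proof}

\begin{proposition}\label{prop:b}
Suppose that $b\ge d-1$, $s\ge b+2$ and $k\le2b+1$. Then $\HH^0\big(G,\Theta\otimes\sG^s(R_2)\big)=0$.
\end{proposition}

\begin{proof}
We have $s\ge d+1$, so Lemma~\ref{lem:b} applies and gives
\[ \HH^0\big(G,\Theta\otimes\sG^s(R_2)\big)\cong\HH^{-1}\big(G,\Theta\otimes(\sC/\sG^s(R_2))\big). \]
It therefore suffices to show that $H^m(G,\Theta\otimes\Sc_\gamma R_2)=0$ whenever $\alpha$, $c$ and $\gamma$ are as in that lemma and $m+c+k-|\alpha|=-1$. From \eqref{eq:gamma} we have $|\gamma|=|\alpha|+c-\alpha_{c+1}=|\alpha|-s$. Hence
\begin{equation}\label{eq:m}
m=|\gamma|+s-k-c-1\ge|\gamma|-b-c.
\end{equation}

The sequence attached to $\Theta\otimes\Sc_\gamma R_2$ in Theorem~\ref{thm:bott}(i) is
\[ (s+1,\ b+2,\ \gamma_1,\ \gamma_2-1,\ \gamma_3-2,\ \dotsc). \]
Its first two entries are in decreasing order, and so are the remaining ones. Let $u$ be the number of indices $i$ with $\gamma_i-i+1>b+2$. At most $2u$ pairs of entries are in increasing order, so there is no cohomology in degrees greater than $2u$.

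Since $c\ge1$, we have
\[ \gamma_1=\alpha_1+1\ge\alpha_{c+1}+1=s+c+1\ge b+c+3. \]
In particular $u\ge1$. Also $\gamma_i\ge3$ for $2\le i\le u$, so $|\gamma|\ge b+c+3u$. By \eqref{eq:m} we get $m\ge3u>2u$, and the group in question vanishes.
\end{proof}

\begin{remark}\label{rmk:sharp}
The non-vanishing statement in Theorem~\ref{thm:main} is known (see \cite{EEL}), and we recall the short argument. We may take $\dim V=3$. Duality for Koszul cohomology on $\PP^2$ \cite{Gre} gives $K_p(r)^*\cong K_{h-3-p}(3d-3-r)$, where $h=\binom{d+2}{2}$. So $K_{2d-1}(2d-1)$ is dual to $K_e(d-2)$, where $e=\binom d2-1$. Let $f_0,\dotsc,f_e$ be a basis of $S^{d-2}$, and let $g$ be a non-zero quadric. Then
\[ \sum_{i=0}^e(-1)^i\,(gf_0\wedge\dotsb\wedge\widehat{gf_i}\wedge\dotsb\wedge gf_e)\otimes f_i \]
is a non-zero cycle in $\Lambda^eS^d\otimes S^{d-2}$. It is not a boundary, because $S^{-2}=0$.
\hfill$\lozenge$
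\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $p\ge0$. Put $b=r-d\ge d-1$ and $k=p+1\le2b+1$. By \eqref{eq:H1}, we have $K_p(r)\cong\HH^1\big(X,\sF(R_1)(b)\big)$. The complex $\sF(R_1)$ has a finite filtration with graded pieces $\sF^s(R_1)$, and $\HH^1\big(X,\sF^s(R_1)(b)\big)=0$ for every $s$ by Lemma~\ref{lem:a} and Proposition~\ref{prop:b}. Hence $K_p(r)=0$. The last assertion is Remark~\ref{rmk:sharp}.
\end{proof}

We turn to Step (c). For $j=1$, the exact sequence in the proof below comes from the familiar operation of deleting a vertex from a matching complex (compare \cite{Bouc,Vu}). We use it for a whole column at once.

\begin{lemma}\label{lem:c}
Suppose that $\Sc_\lambda$ occurs in the functor $K_p(r)$, and that $j:=l(\lambda)\ge1$. Then at least one of the functors $K_{p-j+1}(r-1)$ and $K_{p-j}(r)$ is non-zero.
\end{lemma}

\begin{proof}
Polynomial functors and their natural transformations extend to $\mathbb{Z}/2$-graded vector spaces. As the category of polynomial functors is semisimple, this extension commutes with taking homology. We evaluate on $V':=V\oplus\C\theta$, where $\theta$ is odd. The part of $\Sc_\lambda V'$ of degree $j$ in $\theta$ is $\Sc_{\lambda/(1^j)}V=\Sc_{\hat\lambda}V$ (see \cite{BR}), which is non-zero when $\dim V$ is large. So the part $K_p(r;V')_j$ of degree $j$ in $\theta$ is then non-zero too.

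On the other hand,
\[ \Sym^rV'=S^r\oplus\theta S^{r-1}\qquad\text{and}\qquad\Lambda^p(\Sym^dV')=\bigoplus_i\Lambda^{p-i}S^d\otimes\Sym^i(\theta S^{d-1}). \]
In the Koszul complex of $V'$, the terms whose last tensor factor is divisible by $\theta$ form a subcomplex. The factors $\theta S^{d-1}$ do not contribute to the differential of this subcomplex, since $\theta^2=0$, nor to that of the quotient. Both are therefore direct sums of Koszul complexes of $V$. In degree $j$, the long exact sequence of homology reads
\[ \Sym^{j-1}(S^{d-1})\otimes K_{p-j+1}(r-1;V)\longrightarrow K_p(r;V')_j\longrightarrow\Sym^j(S^{d-1})\otimes K_{p-j}(r;V). \]
As the middle term is non-zero, so is one of the outer terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Np}]
By Theorem~\ref{thm:main}, we have $K_p(2d)=0$ for $p\le2d$, and $K_p(qd)=0$ for $q\ge3$ and $p\le4d$. This gives $N_{2d}$, and shows that the remaining assertions concern only the functors $K_p(2d)$.

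Let $p\ge2d+1$ be minimal such that the functor $K_p(2d)$ is non-zero. Let $\Sc_\lambda$ occur in it, and put $j=l(\lambda)$. Then $K_{p-j}(2d)=0$ by minimality, so $K_{p-j+1}(2d-1)\ne0$ by Lemma~\ref{lem:c}. Theorem~\ref{thm:main} now forces $p-j+1\ge2d-1$, that is, $j\le p-2d+2$. Hence
\begin{equation}\label{eq:dim}
K_p(2d;V)\ne0\qquad\text{whenever}\quad\dim V\ge p-2d+2.
\end{equation}

Suppose that $d\ge4$ and $p=2d+1$. Then $p\le3d-3$, and \eqref{eq:dim} with $\dim V=3$ contradicts the fact that the $d$-th Veronese embedding of $\PP^2$ satisfies $N_{3d-3}$ \cite{Bir,OP}. This proves $N_{2d+1}$ for $d\ge4$. Conjecture~\ref{conj:OP} follows for $d=3$, where $3d-3=2d$, and for $d=4$, where $3d-3=2d+1$. Finally, if the conjecture fails for some $d\ge5$, then $p\le3d-3$, and \eqref{eq:dim} with $\dim V=d-1$ shows that it fails on $\PP^{d-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
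Let $q\ge2$, and let $p\le2d$, or $p\le2d+1$ if $d\ge4$. Tensor the minimal free resolution of $A$ over $S$ with the Koszul complex on a basis of $S^d$. The resulting spectral sequence filters $\Tor_p^{\Sym(S^d)}(A^{(d)},\C)_{p+q}$ by subquotients of direct sums of the spaces $K_{p-i}(qd+id-a)$, where $i\ge0$ and $a$ is a degree occurring in $\Tor_i^S(A,\C)$.

For $i=0$ we have $a=0$, and the space vanishes by Theorem~\ref{thm:Np}. For $i\ge1$ we have $qd+id-a\ge2d$ and $p-i\le2d$, so it vanishes by Theorem~\ref{thm:main}. Finally, $\Tor_p^{\Sym(A_d)}(A^{(d)},\C)_{p+q}$ is a direct summand of the group just considered, since the kernel of $S^d\to A_d$ acts as zero on $A^{(d)}$.
\end{proof}

\section{Open questions}\label{sec:qs}

By Theorem~\ref{thm:Np} and its proof, the first remaining case of Conjecture~\ref{conj:OP} comes down to a single group, in which only partitions with exactly four parts can occur.

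\begin{question}
Is $K_{12}(10;\C^4)=0$ when $d=5$?
\end{question}

Our proof of Theorem~\ref{thm:main} uses only the behaviour of $M$ on lines. The estimate in Proposition~\ref{prop:b} first fails when $k=2b+2$, where the single error term $\alpha=(b+3,b+3)$ appears. When $b=d-1$ this term does contribute, by Remark~\ref{rmk:sharp}. When $b=d\ge4$ it does not, by Theorem~\ref{thm:Np}. This suggests repeating the argument with the first two rows of $\alpha$.

\begin{question}
Is there an analogue of Lemma~\ref{lem:b} that deletes two rows, in which conics or planes play the role of lines? Would it yield property $N_{3d-3}$?
\end{question}

Green's theorem holds over every field, but Theorem~\ref{thm:main} does not. Indeed, for $d=2$ and $\dim V=7$, the multilinear part of $K_2(3)$ is the first homology of the matching complex on seven points, and over the integers this is cyclic of order three \cite{Bouc}.

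\begin{question}
For given $d$, in which positive characteristics does the $d$-th Veronese embedding of every projective space satisfy $N_{2d}$?
\end{question}

\begin{thebibliography}{99}

\bibitem[ACI10]{ACI}
{\sc L.~L.~Avramov, A.~Conca and S.~B.~Iyengar,}
Free resolutions over commutative Koszul algebras,
\textit{Math.~Res.~Lett.} \textbf{17} (2010), 197--210.

\bibitem[BR87]{BR}
{\sc A.~Berele and A.~Regev,}
Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras,
\textit{Adv.~Math.} \textbf{64} (1987), 118--175.

\bibitem[Bir95]{Bir}
{\sc C.~Birkenhake,}
Linear systems on projective spaces,
\textit{Manuscripta Math.} \textbf{88} (1995), 177--184.

\bibitem[Bou92]{Bouc}
{\sc S.~Bouc,}
Homologie de certains ensembles de $2$-sous-groupes des groupes sym\'etriques,
\textit{J.~Algebra} \textbf{150} (1992), 158--186.

\bibitem[BCR11]{BCR}
{\sc W.~Bruns, A.~Conca and T.~R\"omer,}
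Koszul homology and syzygies of Veronese subalgebras,
\textit{Math.~Ann.} \textbf{351} (2011), 761--779.

\bibitem[CT92]{CT}
{\sc C.~Carr\'e and J.-Y.~Thibon,}
Plethysm and vertex operators,
\textit{Adv.~in Appl.~Math.} \textbf{13} (1992), 390--403.

\bibitem[EEL16]{EEL}
{\sc L.~Ein, D.~Erman and R.~Lazarsfeld,}
A quick proof of nonvanishing for asymptotic syzygies,
\textit{Algebr.~Geom.} \textbf{3} (2016), 211--222.

\bibitem[EL12]{EL}
{\sc L.~Ein and R.~Lazarsfeld,}
Asymptotic syzygies of algebraic varieties,
\textit{Invent.~Math.} \textbf{190} (2012), 603--646.

\bibitem[Gre84]{Gre}
{\sc M.~L.~Green,}
Koszul cohomology and the geometry of projective varieties, I and II,
\textit{J.~Differential Geom.} \textbf{19} (1984), 125--171, and \textbf{20} (1984), 279--289.

\bibitem[JPW81]{JPW}
{\sc T.~J\'ozefiak, P.~Pragacz and J.~Weyman,}
Resolutions of determinantal varieties and tensor complexes associated with symmetric and antisymmetric matrices,
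\textit{Ast\'erisque} \textbf{87--88} (1981), 109--189.

\bibitem[Kos61]{Kos}
{\sc B.~Kostant,}
Lie algebra cohomology and the generalized Borel--Weil theorem,
\textit{Ann.~of Math.} \textbf{74} (1961), 329--387.

\bibitem[LO23a]{LO1}
{\sc S.~Law and Y.~Okitani,}
On plethysms and Sylow branching coefficients,
\textit{Algebr.~Comb.} \textbf{6} (2023), 321--357.

\bibitem[LO23b]{LO2}
{\sc S.~Law and Y.~Okitani,}
Some stable plethysms,
\textit{Proc.~Amer.~Math.~Soc.} \textbf{151} (2023), 4557--4564.

\bibitem[Mac95]{Mac}
{\sc I.~G.~Macdonald,}
\textit{Symmetric functions and Hall polynomials}, second ed.,
Oxford University Press, 1995.

\bibitem[Man96]{Man}
{\sc L.~Manivel,}
On the syzygies of flag manifolds,
\textit{Proc.~Amer.~Math.~Soc.} \textbf{124} (1996), 2293--2299.

\bibitem[OP01]{OP}
{\sc G.~Ottaviani and R.~Paoletti,}
Syzygies of Veronese embeddings,
\textit{Compositio Math.} \textbf{125} (2001), 31--37.

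\bibitem[Par22]{Park}
{\sc J.~Park,}
Asymptotic vanishing of syzygies of algebraic varieties,
\textit{Comm.~Amer.~Math.~Soc.} \textbf{2} (2022), 133--148.

\bibitem[Vu15]{Vu}
{\sc T.~Vu,}
$N_6$ property for third Veronese embeddings,
\textit{Proc.~Amer.~Math.~Soc.} \textbf{143} (2015), 1897--1907.

\bibitem[Wey03]{Wey}
{\sc J.~Weyman,}
\textit{Cohomology of vector bundles and syzygies},
Cambridge Tracts in Mathematics \textbf{149}, Cambridge University Press, 2003.

\end{thebibliography}
\end{document}
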